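\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[all]{xy}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Gv}{{\check G}}
\newcommand{\Lv}{{\check L}}
\newcommand{\Mv}{{\check M}}
\newcommand{\Pv}{{\check P}}
\newcommand{\Hv}{{\check H}}
\newcommand{\rhov}{{\check\rho}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\DGC}{\mathsf{DGCoh}_{\mathrm{free}}}
\newcommand{\Dm}[1]{\mathcal{D}^{\mathrm b}_{#1(\fO)\text{\rm-mon}}(\Gr_{#1},k)}
\newcommand{\cD}{\mathcal{D}}
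\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\scK}{\mathscr{K}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\scR}{\mathscr{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Hyperbolic localization and nilpotent cones]{Hyperbolic localization on affine Grassmannians and nilpotent cones of Levi subgroups}
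\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gv$ be a complex reductive group, and let $k$ be a Noetherian ring of finite global dimension in which the bad primes are invertible. We describe the spherical constructible derived categories of $k$-sheaves on the affine Grassmannians of $\Gv$ and of its Levi subgroups in terms of the dual nilpotent cones, in such a way that hyperbolic localization becomes restriction to the nilpotent cone of a Levi subgroup. Achar and Riche proved this for mixed complexes in characteristic $0$, and left the non-mixed case open. For $\mathrm{GL}(n)$ our result holds over $\Z$. We also show that it fails over every field of bad characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $\Gv$ be a complex connected reductive group, with affine Grassmannian $\Gr_\Gv=\Gv(\fK)/\Gv(\fO)$, where $\fK=\C((\varpi))$ and $\fO=\C[[\varpi]]$. Fix a ring of coefficients $k$, and let $G$ be the dual group over $k$. The Satake equivalence identifies representations of $G$ with the perverse objects in the category
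\[
\Dm{\Gv}
\]
of complexes constructible along the $\Gv(\fO)$-orbits. It turns restriction to a Levi subgroup $L$ into a hyperbolic localization functor $\fR^G_L$.

For $k=\C$, Achar and Riche \cite{ar}, building on \cite{gi,abg}, described the whole triangulated category by an equivalence
\[
F_G:\Dm{\Gv}\ \xrightarrow{\sim}\ \DGC^G(\cN_G),
\]
whose target consists of equivariant dg-modules over the ring of functions on the nilpotent cone. They expected an isomorphism of functors
\begin{equation}\label{eqn:intro}
(i^G_L)^*\circ F_G\ \cong\ F_L\circ\fR^G_L,
\end{equation}
where $i^G_L:\cN_L\hookrightarrow\cN_G$ is the inclusion. Their main theorem is the analogue of \eqref{eqn:intro} for mixed versions of these categories. Its proof uses the grading by weights of Frobenius, and \eqref{eqn:intro} itself is left open; see \cite[\S1.3 and \S2.4]{ar}. Two questions remain:
\begin{enumerate}
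\item Are there equivalences satisfying \eqref{eqn:intro} for the ordinary, non-mixed, derived categories?
\item For which rings $k$ do they exist?
\end{enumerate}

\subsection{}

We prove that such equivalences exist whenever $k$ is Noetherian of finite global dimension and the bad primes for $G$ are invertible in $k$ (Theorem \ref{thm:main}). A single family of equivalences works for all pairs $L\subset M$ of standard Levi subgroups. The order of the Weyl group need not be invertible, and in type $A$ one can take $k=\Z$. For fields the condition is optimal (Proposition \ref{prop:bad}).

Part of the result survives with no condition on primes. The equivariant category attached to $M$ is always a category of modules over an $\E_2$-algebra $A_M$ with polynomial cohomology. Both $A_L$ and the hyperbolic localization functor can be recovered from $A_M$ by an algebraic construction (Theorem \ref{thm:general}).

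\subsection{}

In characteristic $0$, the equivariant derived Satake equivalence is due to Bezrukavnikov--Finkelberg \cite{bf}. Its behavior with respect to Levi subgroups is studied at the level of cohomology in \cite{gr,ma,mwy}. The closest result at the level of categories is \cite[Theorem 2.4.3]{glc}, which describes semi-infinite $D$-modules as a bimodule over the spherical categories of $\Gv$ and $\Lv$. It may be possible to extract the case $k=\C$ of our theorem from that work.

In positive characteristic, equivalences for parity sheaves and mixed categories were obtained by Achar--Rider \cite{ard}, Mautner--Riche \cite{mr} and Riche \cite{ri}. A modular derived Satake equivalence, based on Whittaker models, has been announced by Arinkin--Bezrukavnikov \cite{ab}. The point of the present paper is thus the isomorphism \eqref{eqn:intro}, with integral and modular coefficients, rather than the existence of an equivalence for a single group. None of the results quoted in this subsection is used below.

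\subsection{}

Our substitute for weights is fusion. It makes $A_M$ an $\E_2$-algebra, and hyperbolic localization is given by a morphism of $\E_2$-algebras $A_M\to A_L$. In good characteristic both algebras are formal. The morphism need not be determined by its effect on cohomology, and we do not prove that it is formal as an $\E_2$-morphism. We show instead that the part of it which the functor $\fR^M_L$ depends on is determined by its restriction to a subalgebra isomorphic to $A_L$. That restriction can be absorbed into the choice of $F_L$.

The tool for this is a derived form of the algebra $A_0/\sum_{n>0}A_{-n}A_n$ attached to a graded algebra $A$, familiar from the theory of category $\mathcal O$ \cite{blpw}. The other ingredients also have precedents. Higher monoidal structures coming from fusion are constructed in \cite{no}; we give a separate construction since we need hyperbolic localization to respect them. Formality of polynomial $\E_2$-algebras, without a group action, is studied in \cite{ho}, and is applied to derived Satake equivalences in \cite{de}.

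\subsection{Contents of the paper}

Section \ref{sect:statements} contains the statements. The algebras $A_L$ are constructed in Section \ref{sect:fusion}, and their cohomology is computed in Section \ref{sect:ext}. In Section \ref{sect:formality} we prove their formality and define $F_L$. Section \ref{sect:levi} treats restriction to a Levi subgroup, and Section \ref{sect:bad} treats bad characteristic.

\subsection{Conventions}\label{ss:conventions}

The ring $k$ is always commutative, Noetherian and of finite global dimension. We use stable $\infty$-categories as in \cite{lu}, and all tensor products are derived. Modules over an $\E_2$-algebra $R$ form a monoidal category; an \emph{$R$-algebra} is an associative algebra in that category. Extension of scalars along an $\E_2$-morphism $R\to R'$ is monoidal, and restriction is lax monoidal. In particular $R'$ is an $R$-algebra. Commutative algebras graded in even degrees are viewed as $\E_2$-algebras with zero differential. For a reductive $k$-group $L$, we write $\cD(L)$ for the derived category of quasi-coherent sheaves on $BL$, and $(-)^{hL}$ for derived invariants.

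Sheaves are taken in the classical topology, and have bounded support on ind-spaces. For a complex algebraic group $K$ and a finite-dimensional locally compact $K$-space $Z$, let $\cD_K(Z)$ be the equivariant derived category. We use the six operations in the following form (see \cite{hm}): the assignment $Z\mapsto\cD_K(Z)$, $(Z\xleftarrow{a}Y\xrightarrow{b}Z')\mapsto b_!a^*$ is a lax symmetric monoidal functor on correspondences, compatible with restriction of $K$ and with extension of scalars.

\section{Notation and main results}\label{sect:statements}

\subsection{Reminder on the Satake equivalence and hyperbolic localization}

Fix $\check T\subset\check B\subset\Gv$, a maximal torus and a Borel subgroup. The letters $L\subset M$ denote standard Levi subgroups of $G$, with duals $\Lv\subset\Mv$. Let $\Rep(L)$ be the exact category of $L$-modules which are finitely generated and projective over $k$. By \cite{mv}, the perverse sheaves in $\Dm{\Lv}$ form the category of finitely generated $L$-modules. We denote by $\cS_L(V)$ the perverse sheaf attached to $V$, and set $1_L=\cS_L(k)$.

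Let $\Pv\subset\Mv$ be the standard parabolic subgroup with Levi factor $\Lv$. From the maps $\Gr_\Mv\xleftarrow{i}\Gr_\Pv\xrightarrow{p}\Gr_\Lv$ we obtain the functor $h^M_L=p_!i^*$. Let $2\rhov_L$ be the sum of the positive coroots of $L$. The components of $\Gr_\Lv$ are labelled by the characters $\chi$ of $Z(L)$; let $\Theta_L$ be the shift by $[\langle\chi,2\rhov_G-2\rhov_L\rangle]$ on the component $\chi$. We set
\[
\fR^M_L:=\Theta_L\circ h^M_L\circ\Theta_M^{-1},\qquad \cS'_L:=\Theta_L^{-1}\circ\cS_L.
\]
On perverse sheaves, $\fR^M_L$ is a tensor functor for the fusion product, and corresponds to restriction from $M$ to $L$; see \cite[\S\S5.3.27--31]{bd} and \cite[\S15]{bar}.

\subsection{Nilpotent cones}\label{ss:cones}

In small characteristic the Lie algebra depends on the isogeny class, so we fix a convenient model. Let $H=\prod_iH_i$, where $i$ runs over the irreducible components of the root system of $G$. In type $A_{n-1}$ we take $H_i=\mathrm{GL}(n)$. In the other types we take $H_i=(G_i\times T_i)/Z(G_i)$, where $G_i$ is the simply connected group of that type and $T_i$ is its maximal torus.

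Let $H_L\subset H$ be the Levi subgroup corresponding to $L$, and let $\fh_L$ be its Lie algebra. Since $H$ and $G$ have the same adjoint group, $L$ acts on $\fh_L$, and the complex dual group $\Hv_L$ acts on $\Gr_\Lv$ by conjugation. The derived group of $H_L$ is simply connected and its center is a torus. Hence its roots and coroots are indivisible, and $\pi_1(\Hv_L)$ is torsion-free. We write $\pr:\fh_M\to\fh_L$ for the projection along root spaces.

Let $\Lambda$ be the ring obtained from $\Z$ by inverting the bad primes for $G$. Over $\Lambda$ the Lie algebra of $H_i$ is either $\mathfrak{gl}(n)$ or $\mathrm{Lie}(G_i)\oplus\mathrm{Lie}(T_i)$, so $\fh_G$ has a perfect invariant symmetric form (see \cite[I, \S\S4--5]{ss}). We use it to identify $\Sym(\fh_L)$ with $\Lambda[\fh_L]$; then $\pr$ becomes restriction of functions. Let $\cN_L\subset\fh_L$ be the $\Lambda$-scheme defined by the invariants of positive degree. Over $\C$ it is the usual nilpotent cone of $L$. There are closed embeddings $i^M_L:\cN_L\hookrightarrow\cN_M$.

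If $Z$ is a closed $L$-stable cone in an $L$-module, we view $k[Z]$ as a dg-algebra with zero differential and linear functions in degree $2$. Let $\DGC^L(Z)$ be the thick subcategory of the derived category of equivariant dg-modules generated by the objects $k[Z]\otimes V$, for $V\in\Rep(L)$.

\subsection{Restriction to a Levi subgroup}

\begin{thm}\label{thm:main}
Assume that the bad primes for $G$ are invertible in $k$. There is a family of $k$-linear triangulated equivalences
\[
F_L:\Dm{\Lv}\ \xrightarrow{\sim}\ \DGC^L(\cN_L),
\]
indexed by the standard Levi subgroups of $G$, with the following properties.
\begin{enumerate}
\item We have $F_L(1_L)\cong k[\cN_L]$, and there is a bifunctorial isomorphism $F_L(\cF\star\cS_L(V))\cong F_L(\cF)\otimes V$ for $V\in\Rep(L)$.
\item For all $L\subset M$, the two compositions in the square
\[
\xymatrix@C=1.6cm{
\Dm{\Mv}\ar[r]^-{F_M}\ar[d]_-{\fR^M_L}&\DGC^M(\cN_M)\ar[d]^-{(i^M_L)^*}\\
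\Dm{\Lv}\ar[r]^-{F_L}&\DGC^L(\cN_L)}
\]
are isomorphic functors.
\end{enumerate}
The same holds for the $\Hv_L$-equivariant versions of the left-hand categories, with $\fh_L$ in place of $\cN_L$.
\end{thm}

\begin{rmk}
Over a field the objects $\cS_L(V)$ generate the left-hand side as a triangulated category, so direct summands are not needed on the right-hand side. For $k=\C$ our categories are therefore those of \cite{ar}. The functors $F_L$ are constructed differently, and we do not compare them with the functors defined there.
\end{rmk}

\begin{prop}\label{prop:bad}
Let $k$ be a field whose characteristic is bad for $G$. Let $\fg'$ be the Lie algebra of a split reductive $k$-group with the same adjoint group as $G$, and let $Z\subset\fg'$ be any closed $G\times\Gm$-stable subscheme. There is no $k$-linear triangulated equivalence $F:\Dm{\Gv}\to\DGC^G(Z)$ such that $F(\cS_G(V))\cong k[Z]\otimes V$ functorially in $V$.
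\end{prop}

This does not exclude descriptions by means of schemes which are not contained in the Lie algebra. We do not decide whether these exist.

\subsection{Arbitrary coefficients}

Let $A$ be an $\E_2$-algebra in $\cD(L)$. Given a central cocharacter of $L$, we define in \S\ref{ss:beta} an $\E_2$-algebra $\beta(A)$ and a morphism of associative algebras $\pi:A\to\beta(A)$.

\begin{thm}\label{thm:general}
For any $k$, there are augmented-invariant $\E_2$-algebras $A_L$ in $\cD(L)$, in the sense that $A_L^{hL}$ is augmented, with $H^\bullet(A_L)\cong\Sym(\fh_L[-2])$ and with the following properties.
\begin{enumerate}
\item The category $\Dm{\Lv}$, respectively its $\Hv_L$-equivariant version, is equivalent to the thick subcategory generated by the free equivariant modules over $k\otimes_{A_L^{hL}}A_L$, respectively over $A_L$.
\item For $L\subset M$ and the cocharacter $2\rhov_M-2\rhov_L$, there is an equivalence of $\E_2$-algebras $\beta(A_M)\simeq A_L$. It identifies the equivariant version of $\fR^M_L$ with restriction to $L$ followed by extension of scalars along $\pi$.
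\end{enumerate}
\end{thm}

\section{Fusion and hyperbolic localization}\label{sect:fusion}

In this section $k$ is arbitrary, and $K$ is either $\Hv_L$ or the trivial group. Let $\scC^K_L\subset\cD_K(\Gr_\Lv)$ consist of the objects whose underlying complex is in $\Dm{\Lv}$. Every finitely generated $L$-module has a finite resolution by objects of $\Rep(L)$. Thus $\scC_L^K$ is the thick subcategory generated by the $\cS'_L(V)$.

\subsection{Reminder on Beilinson--Drinfeld Grassmannians}

For a finite set $I$, let $\Gr_{\Lv,I}\to\C^I$ be the Beilinson--Drinfeld Grassmannian of the affine line. Its fiber over $(z_i)$ is a product of copies of $\Gr_\Lv$ indexed by the set $\{z_i\}$. A family $V=(V_i)_{i\in I}$ in $\Rep(L)$ defines a $K$-equivariant \emph{fusion sheaf} $\cS_I(V)$. We normalize it so that its restriction to this fiber is $\boxtimes_z\,\cS'_L(\bigotimes_{z_i=z}V_i)$. The following properties are standard; see \cite[\S5]{mv} and \cite{bar}.
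\begin{itemize}
\item[(F1)] Fusion sheaves are compatible with restriction to diagonals, with factorization, and with adding a point labelled by the trivial module. They are equivariant for affine transformations of the line.
\item[(F2)] The complex $\cS_I(V)$ is the proper direct image of a twisted external product on the convolution Grassmannian. Locally on the latter, the space and the complex are constant families over $\C^I$.
\item[(F3)] The functor $p_!i^*$ for $\Gr_{\Mv,I}\leftarrow\Gr_{\Pv,I}\to\Gr_{\Lv,I}$ sends $\cS_I(V)$ to $\cS_I(V|_L)$.
\end{itemize}
For (F3), recall that $p_!i^*$ preserves universal local acyclicity of these sheaves, by Braden's theorem \cite{br}. Both complexes are then, up to shifts, intermediate extensions from the locus of distinct points, where they agree. See \cite[\S15]{bar} and \cite[\S VI.9]{fs}.

\subsection{Families of points in a disk}

Let $\mathsf{Disk}$ be the colored operad whose colors are the round open disks in $\C$, with one operation $(D_1,\dots,D_n)\to D$ when the $D_j$ are disjoint and contained in $D$. An $\E_2$-algebra in a symmetric monoidal $\infty$-category is the same as a $\mathsf{Disk}$-algebra in which all unary operations act by equivalences. This is \cite[Theorem 5.4.5.9]{lu}; see \cite[\S2]{cc} for this formulation.

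For a disk $D$ we define a category $\scK(D)$. An object is a pair $\kappa=(Y,x)$, where $Y$ is a nonempty compact convex subset of some $\mathbb R^n$ and $x$ is a finite set of continuous maps $Y\to D$. A morphism $(Y,x)\to(Y',x')$ is a continuous map $g:Y'\to Y$ with $xg\subset x'$. Products of the spaces $Y$ and unions of the sets $x$ make $D\mapsto\scK(D)$ a $\mathsf{Disk}$-algebra in categories. Let $\scK\to\mathsf{Disk}$ be the associated cocartesian fibration of operads.

Set $\Gr_\kappa=Y\times_{\C^x}\Gr_{\Lv,x}$. An operation $(\kappa_1,\dots,\kappa_n)\to\kappa$ of $\scK$ consists of maps $g_j:Y\to Y_j$ with $x_jg_j\subset x$. By factorization it defines a correspondence
\[
\textstyle\prod_j\Gr_{\kappa_j}\ \longleftarrow\ \Gr_{(Y,\,\bigcup_jx_jg_j)}\ \longrightarrow\ \Gr_\kappa,
\]
whose second arrow is a closed embedding. These correspondences compose as the operations do. Each injects into the product of its source and target, so it has no nontrivial automorphism and there is no coherence condition to check. By \S\ref{ss:conventions}, the categories $\cD_K(\Gr_\kappa)$ form a $\scK$-algebra.

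Let $\scC(\kappa)\subset\cD_K(\Gr_\kappa)$ be the thick subcategory generated by the pullbacks of fusion sheaves. By (F1), $\scC$ is a $\scK$-algebra in the $\infty$-category $\mathsf{Cat}_k$ of small idempotent-complete $k$-linear stable categories.

\begin{lem}\label{lem:colimit}
Let $c\in D$ and $\kappa_0=(\pt,\{c\})$. The functor
\[
e:\scC_L^K=\scC(\kappa_0)\to\varinjlim_{\kappa\in\scK(D)}\scC(\kappa)
\]
is an equivalence.
\end{lem}

\begin{proof}
Consider the two endofunctors of $\scK(D)$ given by
\[
\kappa^\flat=(Y,\{c\}),\qquad
\kappa^\sharp=\bigl(Y\times[0,1],\ \{(y,t)\mapsto c+t(a(y)-c)\}_{a\in x}\bigr).
\]
There are natural morphisms
\begin{equation}\label{eqn:zigzag}
\kappa\ \xleftarrow{\,t=1\,}\ \kappa^\sharp\ \xrightarrow{\,t=0\,}\ \kappa^\flat\ \longleftarrow\ \kappa_0.
\end{equation}
We claim that $\scC$ inverts the two outer ones. Both give functors which are surjective on generators, so it suffices to check full faithfulness on generators. For the last morphism this holds because $Y$ is convex.

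For the first one, let $j$ be the inclusion of $\{t>0\}$ in $\Gr_{\kappa^\sharp}$. A generator $\cF$ satisfies $\cF\cong j_*j^*\cF$. Indeed this property is local, holds for a complex which is constant in $t$, and is preserved by proper direct image; so it follows from (F2). Hence $j^*$ is fully faithful on generators. By (F1), dilation with center $c$ identifies $\{t>0\}$ with $\Gr_\kappa\times(0,1]$, and $j^*\cF$ with the pullback of $\cF|_{t=1}$. The claim follows.

Now \eqref{eqn:zigzag} gives a cocone on $\scC$ with vertex $\scC(\kappa_0)$, that is, a functor $q:\varinjlim\scC\to\scC(\kappa_0)$. The tautological cocone is compatible with the morphisms \eqref{eqn:zigzag}, naturally in $\kappa$; hence $eq\simeq\id$. For $\kappa=\kappa_0$ the middle morphism is also inverted by $\scC$, so $qe$ is an equivalence.
\end{proof}

\subsection{The fusion product}

We twist the symmetry of $\Rep(L)$ by the Koszul sign rule for the parity given by $(2\rhov_G)(-1)\in Z(G)$. This changes neither the monoidal structure, nor the symmetry on modules where $Z(G)$ acts trivially.

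\begin{prop}\label{prop:fusion}
The categories $\scC^K_L$ have $\E_2$-monoidal structures such that the functors $h^M_L$, the forgetful functors and extension of scalars form a commutative diagram of $\E_2$-monoidal functors. The functors $\cS'_L$ are $\E_2$-monoidal, and as such they intertwine restriction with $h^M_L$. The product of $\cF$ and $\cS'_L(V)$ is bifunctorially isomorphic to $\cF\star\cS'_L(V)$.
\end{prop}

\begin{proof}
Take the operadic left Kan extension of $\scC$ along $\scK\to\mathsf{Disk}$ \cite[\S3.1.3]{lu}. Its value at $D$ is a colimit over the category of lists $(\kappa_1,\dots,\kappa_n)$ lying over disjoint disks in $D$. The inclusion of $\scK(D)$ in this category has a left adjoint, namely the product of the list, and is therefore cofinal. By Lemma \ref{lem:colimit} the value is $\scC^K_L$. Using the same point $c$ for $D\subset D'$, we see that unary operations are equivalences. This gives the $\E_2$-structure.

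The correspondences defined by $\Pv$ commute with base change in $Y$ and with factorization. They also commute with the closed embeddings above, since a point of $\Gr_\Pv$ over the base point of $\Gr_\Mv$ is the base point. They compose in the expected way for chains of Levi subgroups, and again have no automorphisms. By (F3) we get a commutative diagram of $\scK$-algebras, and we apply the Kan extension to it.

The objects $\cS'_L(V)$ span a full subcategory which is stable under the product and has discrete mapping spaces. It is thus an ordinary braided category, and the $h^M_L$ restrict to ordinary braided functors. Their constraints are obtained by moving two or three points in the plane, along which the objects vary as fusion sheaves. These are the fusion constraints of \cite[\S5]{mv} and \cite[\S15]{bar}, before the change of signs of \cite[\S6]{mv}. That change involves the parity $(2\rhov_L)(-1)$, and $\Theta_L$ contributes $(2\rhov_G-2\rhov_L)(-1)$. This proves the second assertion.

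Finally, let $\kappa$ be a pair of distinct points. Form the twisted product of $\cF$ and $\cS'_L(V)$ on the convolution Grassmannian over $\kappa^\sharp$, as in \cite{ga}, and push it forward to $\Gr_{\kappa^\sharp}$. The result lies in $\scC(\kappa^\sharp)$, as one checks when $\cF$ is a generator. It restricts to $\cF\boxtimes\cS'_L(V)$ at $t=1$, and to $\cF\star\cS'_L(V)$ at $t=0$. The last assertion follows from the definition of the functor $q$ in Lemma \ref{lem:colimit}.
\end{proof}

\subsection{The algebras $A_L$ and $N_L$}\label{ss:algebras}

Let $\scR_L=\Ind\cD^{\mathrm b}(\Rep(L))$. An exact functor from an exact category to a stable category extends uniquely to the bounded derived category \cite[\S7.4]{bckw}. Applying this in each variable, we extend $\cS'_L$ to a colimit-preserving $\E_2$-monoidal functor $\scR_L\to\Ind\scC^K_L$. Let $\Psi$ be its right adjoint. Then $\Psi(1_L)$ is an $\E_2$-algebra, which we denote by
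\[
A_L\quad\text{if }K=\Hv_L,\qquad\qquad N_L\quad\text{if }K=\{1\}.
\]

The category $\scR_L$ is generated by compact dualizable objects, whose images are compact generators. So $\Psi$ is conservative, preserves colimits and satisfies the projection formula. By the Barr--Beck theorem \cite[\S4.8.5]{lu}, it induces equivalences of $\scR_L$-module categories
\begin{equation}\label{eqn:modules}
\Ind\scC_L^{\Hv_L}\simeq\Mod_{A_L}(\scR_L),\qquad
\Ind\scC_L^{\{1\}}\simeq\Mod_{N_L}(\scR_L),
\end{equation}
sending $\cS'_L(V)$ to the free module on $V$. Proposition \ref{prop:fusion} provides commutative squares of $L$-equivariant $\E_2$-algebras
\begin{equation}\label{eqn:square}
\vcenter{\xymatrix@R=0.6cm{A_M\ar[r]^-{f^M_L}\ar[d]&A_L\ar[d]\\ N_M\ar[r]&N_L,}}
\end{equation}
with $f^M_Lf^G_M\simeq f^G_L$. Under \eqref{eqn:modules}, the functors $h^M_L$ and the forgetful functors become extension of scalars along these morphisms.

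The complex of $k$-modules underlying $X\in\scR_L$ is $\RHom(k,k[L]\otimes X)$. Hence the complex underlying $\Psi(\cF)$ is
\begin{equation}\label{eqn:underlying}
\varinjlim_V\ \RHom(\cS'_L(V^*),\cF),
\end{equation}
where $V$ runs over the scalar extensions of the finitely generated submodules of $\Z[L]$. For $\cF=1_L$ this equals $\varinjlim\RHom(1_L,\cS'_L(V))$. It follows that $A_L$ and $N_L$ commute with change of $k$. As $\Ext^1_L(k,k[L])=0$, both satisfy
\begin{equation}\label{eqn:connected}
H^{<0}=0,\qquad H^0=k,\qquad H^1=0.
\end{equation}
Only the neutral component of $\Gr_\Lv$ contributes, so $Z(L)$ acts trivially and the sign twist plays no role. The bounded below parts of $\scR_L$ and $\cD(L)$ agree, and we view $A_L$ and $N_L$ as algebras in $\cD(L)$. Note that $N_T=k$, and $H^\bullet(A_T)=H^\bullet(B\Hv_T)=\Sym(\fh_T[-2])$.

Let $R_L:=A_L^{hL}$. This is the algebra of endomorphisms of $1_L$ in the equivariant category, so $H^\bullet(R_L)=H^\bullet(B\Hv_L)$. It has an $\E_2$-augmentation $\epsilon_L:R_L\to N_L^{hL}=k$.

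\begin{lem}\label{lem:EM}
The natural morphism of associative algebras $k\otimes_{R_L}A_L\to N_L$ is an equivalence.
\end{lem}

\begin{proof}
For $\cE$ in the constructible equivariant derived category of a point, consider the natural morphism from $k\otimes_{R_L}R\Gamma_{\Hv_L}(\cE)$ to the complex underlying $\cE$. It is an equivalence for the constant sheaf, which generates this category since $\Hv_L$ is connected. Apply this to the costalk of $\cS'_L(V)$ at the base point, and pass to the colimit over $V$.
\end{proof}

\section{An equivariant $\Ext$-algebra}\label{sect:ext}

In this section we prove the following statement, which for $k=\C$ goes back to \cite{abg,bf}.

\begin{prop}\label{prop:cohomology}
For any $k$ there are $L$-equivariant isomorphisms of graded algebras $H^\bullet(A_L)\cong\Sym(\fh_L[-2])$, under which $f^M_L$ induces $\pr$.
\end{prop}

We fix $L$, and write $A=A_L$, $f=f^L_T$, $K=\Hv_L$ and $d=\dim K$. Forgetting the action of $L$, we augment $A$ by the $\E_2$-morphism $A\to N_T=k$.

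\subsection{A criterion for polynomial cohomology}

\begin{lem}\label{lem:hopf}
Let $k$ be a field, and let $A$ be any augmented $\E_2$-algebra over $k$ satisfying \eqref{eqn:connected}.
\begin{enumerate}
\item An $A$-module with cohomology in degree $0$ only is a direct sum of copies of $k$.
\item If $k\otimes_Ak$ has no cohomology in degrees $>d$, and $\dim H^2(A)\ge d$, then $\dim H^2(A)=d$ and $H^\bullet(A)$ is the symmetric algebra on $H^2(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Pass to strictly unital minimal $A_\infty$-models. An operation on the module with $n\geq1$ arguments in $H^{>0}(A)$ raises the degree by at least $n+1$, so it vanishes.

(2) The bar construction is a monoidal functor from augmented associative algebras to coalgebras. Hence $B=H^\bullet(k\otimes_Ak)$ is a graded bialgebra. By \eqref{eqn:connected} it is connected, and $B^1=H^2(A)$. Elements of $B^1$ are primitive. Choose linearly independent $b_1,\dots,b_d\in B^1$, and let $B'$ be the Hopf subalgebra that they generate. The iterated coproduct of $b_1\cdots b_d$ has component $\sum_\sigma\pm b_{\sigma(1)}\otimes\dots\otimes b_{\sigma(d)}$ in $(B^1)^{\otimes d}$, so $B'$ is nonzero in degree $d$.

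A connected graded Hopf algebra is free over any graded Hopf subalgebra \cite[Theorem 4.4]{mm}. Since $B^{>d}=0$, this forces $B=B'$; in particular $\dim B^1=d$. The iterated coproducts define a morphism of Hopf algebras from $B$ to the shuffle algebra on $B^1$, with image $\bigwedge(B^1)$. The same freeness argument, applied to the duals, shows that $B\cong\bigwedge(B^1)$.

By \eqref{eqn:connected}, $A$ is the cobar construction of its bar construction, and the cobar filtration is finite in each degree. We get a multiplicative spectral sequence from $\mathrm{Cotor}^B(k,k)=\Sym(B^1)$, with $B^1$ in total degree $2$, to $H^\bullet(A)$. It degenerates by parity. Thus the commutative algebra $H^\bullet(A)$ is generated in degree $2$, and has the Poincar\'e series of a polynomial ring in $d$ variables.
\end{proof}

\subsection{A geometric model for the augmentation module}

The next lemma plays the role that Whittaker models have in other approaches.

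\begin{lem}\label{lem:W}
Let $k$ be a field.
\begin{enumerate}
\item The complex $k\otimes_Ak$ has no cohomology in degrees $>d$.
\item Every element of $H^\bullet(A_T\otimes_Ak)$ is killed by a power of $H^{>0}(A_T)$.
\end{enumerate}
\end{lem}

\begin{proof}
We work on the neutral component of $\Gr_\Lv$, which is also that of $\Gr_K$. There $\scC^K_L$ is the $K(\fO)$-equivariant constructible derived category, because the kernel of $K(\fO)\to K$ is pro-unipotent. In particular it has a $t$-exact convolution product.

For a coweight $\mu$, let $e_\mu$ be the corresponding point. Let $\nu$ be the sum of the positive roots of $L$, and let $\lambda=n\nu$ with $n\geq1$. Let $j:\Gr^\lambda\to\Gr_K$ be the inclusion of the orbit of $e_\lambda$; this orbit contains $e_{-\lambda}$. The stabilizer of $e_\lambda$ is an extension of $\Hv_T$ by a pro-unipotent group. Let $\cE_\lambda$ be the equivariant complex on $\Gr^\lambda$ obtained from $k$ by the right adjoint of the functor ``stalk at $e_\lambda$''. Its cohomology sheaves are constant, with stalk $H^\bullet(\Hv_T)$. With $m=\dim\Gr^\lambda$, set
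\[
\Delta_\lambda=j_!\underline k[m],\qquad\nabla_\lambda=j_*\underline k[m],\qquad
\nabla'_\lambda=j_*\cE_\lambda[m],\qquad\cW_n=\nabla'_\lambda\star\nabla_\lambda.
\]

\emph{Step 1: $\cW_n$ lies in perverse degrees $[0,d]$.} Let $a$ be the dimension of the flag variety of $K$. This variety is covered by $a+1$ affine open sets, and so is $\Gr^\lambda$, which is affine over it. By Artin vanishing and the \v Cech resolution, $\nabla_\lambda$ lies in perverse degrees $[0,a]$. Hence $\nabla'_\lambda$ lies in degrees $[0,a+\dim\Hv_T]$. It remains to note that $d=2a+\dim\Hv_T$.

\emph{Step 2: if $\cF$ is perverse and $n\gg0$, then $\RHom(\cF,\cW_n)$ lies in degree $0$.} The functor $(-)\star\Delta_\lambda$ is left adjoint to $(-)\star\nabla_\lambda$. Using the definition of $\cE_\lambda$ and base change, we find
\[
\RHom(\cF,\cW_n)\cong\RHom(\cF\star\Delta_\lambda,\nabla'_\lambda)
\cong\bigl((\cF\star\Delta_\lambda)_{e_\lambda}[-m]\bigr)^*
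\cong R\Gamma_c(\varpi^\lambda\Gr^\lambda,\cF)^*.
\]
Let $\check U^-$ be the unipotent radical of the negative Borel subgroup of $K$, and let $\fT_\mu=\check U^-(\fK)e_\mu$. The support $Z$ of $\cF$ meets finitely many $\fT_\mu$. The groups $\varpi^\lambda\check U^-(\fO)\varpi^{-\lambda}$ exhaust $\check U^-(\fK)$, so for $n\gg0$ we have
\[
\varpi^{-\lambda}(Z\cap\fT_\mu)\subset K(\fO)e_{\mu-\lambda}
\]
for all these $\mu$. For $n\gg0$ the coweights $\mu-\lambda$ are also antidominant, so this orbit is $\Gr^\lambda$ exactly when $\mu=0$. Thus $Z\cap\varpi^\lambda\Gr^\lambda=Z\cap\fT_0$. Finally, $R\Gamma_c(\fT_0,\cF)$ lies in degree $0$ by \cite[Theorem 3.5]{mv}, applied to the negative Borel subgroup.

\emph{Step 3: transition morphisms.} The convolution map for $(\lambda,\nu)$ is an isomorphism over the open orbit $\Gr^{\lambda+\nu}$ of its image. Adjunction therefore gives morphisms $\Delta_{\lambda+\nu}\to\Delta_\lambda\star\Delta_\nu$ and $\nabla'_\lambda\star\Delta_\nu\to\nabla'_{\lambda+\nu}$ which are isomorphisms on this orbit. Convolving with $\Delta_\nu$ and composing with them gives maps
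\[
\Hom(\cF\star\Delta_\lambda,\nabla'_\lambda)\to\Hom(\cF\star\Delta_{\lambda+\nu},\nabla'_{\lambda+\nu}),
\]
natural in $\cF$, hence a morphism $\cW_n\to\cW_{n+1}$. For $\cF=1_L$ this is an isomorphism of one-dimensional spaces, as one sees on the open orbits.

\emph{Step 4: conclusion.} Let $\cW=\varinjlim\cW_n$ in $\Ind\scC^K_L$, and let $X$ be the $A$-module underlying $\Psi(\cW)$. By Step 2 and \eqref{eqn:underlying}, $X$ lies in degree $0$, and the functor $V\mapsto\Hom(\cS'_L(V^*),\cW)$ is exact. So $X$ contains $\Hom(1_L,\cW)$, which is nonzero by Step 3. By Lemma \ref{lem:hopf}(1), $X$ is a nonzero direct sum of copies of $k$.

The functor $k\otimes_A\Psi(-)$ preserves colimits and sends $\cS'_L(V)$ to $V$. By Step 1, $k\otimes_AX$ lies in degrees $[0,d]$. This proves (1).

The ring $H^\bullet(BK)$ acts on $\cW_n$ through $\Ext^\bullet(\nabla'_\lambda,\nabla'_\lambda)\cong H^\bullet(\Hv_T)^*$, which is finite-dimensional. The functor $h^L_T$ is linear over $H^\bullet(BK)$, and $H^\bullet(A_T)=H^\bullet(B\Hv_T)$ is finite over this ring. Hence a power of $H^{>0}(A_T)$ kills the cohomology of $A_T\otimes_A\Psi(\cW_n)$. Passing to the colimit gives (2).
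\end{proof}

\begin{lem}\label{lem:field}
Let $k$ be a field, and assume that $\dim H^2(A)\geq d$. Then $H^\bullet(A)$ is a polynomial ring on $d$ generators of degree $2$, and $f:H^2(A)\to\fh_T$ is surjective.
\end{lem}

\begin{proof}
The first claim follows from Lemmas \ref{lem:hopf} and \ref{lem:W}. Let $b_1,\dots,b_d$ be a basis of $H^2(A)$. The tensor product over $A$ of the modules $\cone(b_i:A[-2]\to A)$ has cohomology $k$, so it is the augmentation module. Hence $A_T\otimes_Ak$ is the tensor product of the modules $\cone(f(b_i))$. For an $A_T$-module $X$, the cohomology of $X\otimes\cone(b)$ contains $H^\bullet(X)/b$. By induction, the support of the finitely generated module $H^\bullet(A_T\otimes_Ak)$ contains the common zeros of the linear forms $f(b_i)$. By Lemma \ref{lem:W}(2), these forms span $\fh_T$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cohomology}}

First let $k=\Q$. Consider the maps
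\[
\theta:H^2(A)\to\Q[L]\otimes\fh_T,\qquad\theta':\fh_L\to\Q[L]\otimes\fh_T,
\]
given by $\theta(b)(g)=f(gb)$ and $\theta'(y)(g)=\pr(gy)$. The map $\theta'$ is injective, because every nonzero submodule of $\fh_L$ has the weight $0$. We claim that its image lies in that of $\theta$.

The center of $\fh_L$ is $H^2(BK)$. It maps to the invariants of $H^2(A)$, and its composition with $f$ is the inclusion in $\fh_T$. It remains to treat $\fd=[\fh_L,\fh_L]$. As in \cite{gi}, we use the determinant line bundle, here for the adjoint representation of $K$. Up to a global sign, its weight at $e_\mu$ is $\gamma(\mu)=\sum_{\check\alpha}\langle\mu,\check\alpha\rangle\check\alpha$, where the sum is over the coroots of $H_L$. The map $\gamma$ is equivariant for the Weyl group, and extends to an isomorphism of $L$-modules $\gamma:\fd^*\to\fd$.

Let $V=\fd$. The equivariant Chern class of the line bundle is a morphism $\cS_L(V)\to\cS_L(V)[2]$. Under \eqref{eqn:modules}, its matrix coefficients give a morphism of $L$-modules $c:V^*\otimes V\to H^2(A)$. The semi-infinite orbit through $e_\mu$ contracts onto $e_\mu$ equivariantly for $\Hv_T$. So after applying $h^L_T$, the Chern class acts on the weight space $V_\mu$ by $\gamma(\mu)$. This means that
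\[
f(c(\xi\otimes v))=\sum_\mu\xi(v_\mu)\gamma(\mu)=\pr\bigl(\gamma(m(\xi\otimes v))\bigr),
\]
where $m:V^*\otimes V\to\fd^*$ is the surjection dual to the action map. Hence $\theta c=\theta'\gamma m$, which proves the claim.

In particular $\dim H^2(A)\geq d$, and Lemma \ref{lem:field} gives equality. Thus $\theta$ and $\theta'$ identify $H^2(A)$ with $\fh_L$, in such a way that $f=\pr$.

Now let $k=\Z$ and $E=H^2(A)$. Since $H^1(A\otimes\F_p)=0$ for all $p$, the group $E$ is torsion-free. It is therefore an $L$-submodule of $\fh_L\otimes\Q$ which spans this space. Its part of weight zero lies in $\fh_T$, because $f$ is defined over $\Z$. Let $X_\alpha$ denote the Chevalley generators of the root spaces. If $qX_\alpha\in E$, then applying $X_{-\alpha}$ shows that $q\check\alpha\in\fh_T$; as $\check\alpha$ is indivisible, $q\in\Z$. So $E\subset\fh_L$, and $E$ is free of rank $d$.

Since $E/p$ embeds in $H^2(A\otimes\F_p)$, Lemma \ref{lem:field} applies over $\F_p$. It shows that this embedding is bijective, and that $E\to\fh_T$ is surjective modulo every $p$. Hence $E\supset\fh_T$. As $\alpha$ is indivisible, $X_\alpha\in[X_\alpha,\fh_T]\subset E$. We conclude that $E=\fh_L$.

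The graded group $\Sym(\fh_L[-2])$ is free, so the algebra morphism $\Sym(\fh_L[-2])\to H^\bullet(A)$ lifts to a morphism of complexes. By Lemma \ref{lem:field}, its cone vanishes after tensoring with $\Q$ and with each $\F_p$. It is therefore an equivalence. The case of any $k$ follows by base change.

Finally, $f^M_L$ and $\pr$ are two morphisms of $L$-modules $\fh_M\to\fh_L$ with the same projection to $\fh_T$. They agree over $\Q$ because $\theta'$ is injective, hence over $\Z$ and over any $k$. \qed

\section{Formality}\label{sect:formality}

In this section $k=\Lambda$. Let $S_L=\Sym(\fh_L[-2])$, and let $I_L\subset S_L$ be the subalgebra of invariants.

\subsection{Reminder on invariants}

\begin{lem}\label{lem:invariants}
\begin{enumerate}
\item We have $H^{>0}(L,\Sym^m(\fh_L^*)\otimes\Sym^n(\fh_L))=0$ for all $m,n\geq0$. In particular $I_L\simeq S_L^{hL}$.
\item The algebra $I_L$ is polynomial, and $\Lambda\otimes_{I_L}S_L\simeq\Lambda[\cN_L]$. The latter is a free $\Lambda$-module.
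\end{enumerate}
\end{lem}

\begin{proof}
(1) These groups are finitely generated, so it suffices to prove the vanishing over fields of good characteristic. There the algebra of functions on the Lie algebra has a good filtration, both for $\mathrm{GL}(n)$ and for the simply connected simple groups not of type $A$ \cite[\S4]{aj}. Good filtrations are preserved by tensor products and by restriction to Levi subgroups \cite{mat}, and they pass to direct summands. Since $\fh_L\cong\fh_L^*$ is a direct summand of $\fh_G$, our module has a good filtration. Hence it has no higher cohomology.

(2) By (1) and Proposition \ref{prop:cohomology}, $I_L=H^\bullet(R_L)=H^\bullet(B\Hv_L;\Lambda)$. As $\pi_1(\Hv_L)$ is torsion-free, the torsion primes of $\Hv_L$ are bad for $G$. So this is a polynomial ring on $r=\dim\Hv_T$ homogeneous generators $y_i$ \cite{bo}. Over each residue field of $\Lambda$, the ring $\Sym(\fh_T)=H^\bullet(B\Hv_T)$ is finite over it. The $y_i$ and the root vectors thus form a homogeneous system of parameters of $\Sym(\fh_L)$, and $(y_i)$ is a regular sequence over each residue field. The claim follows by considering the Koszul complex degree by degree.
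\end{proof}

\subsection{Cells of polynomial $\E_2$-algebras}

We write $\Gamma^n$ for divided powers.

\begin{lem}\label{lem:cells}
Let $U$ be an object of $\Rep(L)$, graded in even degrees $\geq2$, and let $S=\Sym(U)$. As an $\E_2$-algebra in $\cD(L)$, $S$ is the colimit of a sequence $\Lambda=S^{(0)}\to S^{(1)}\to\cdots$ with the following properties. The algebra $S^{(1)}$ is free on $U$. For every $\E_2$-algebra $A$ there are fiber sequences
\[
\Map_{\E_2}(S^{(n)},A)\to\Map_{\E_2}(S^{(n-1)},A)\to\Map_{\cD(L)}(Q_n[-1],A),
\]
where $H^\bullet(Q_n)\cong\Gamma^n(U[2])[-2]$.
\end{lem}

\begin{proof}
We work with an auxiliary grading in which $U$ has degree $1$, and denote its components by $X(n)$. Suppose that $S^{(n-1)}\to S$ is an equivalence in auxiliary degrees $<n$. Let $Q_n$ be the cone of $S^{(n-1)}(n)\to S(n)$. Define $S^{(n)}$ as the pushout of
\[
\Lambda\leftarrow\mathrm{Free}_{\E_2}(Q_n[-1])\to S^{(n-1)}.
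\]
Then $S^{(n)}\to S$ is an equivalence in auxiliary degrees $\leq n$. This gives the sequence and the fiber sequences.

The functor of derived $\E_2$-indecomposables preserves colimits, so $Q_n$ is the component of auxiliary degree $n$ of the indecomposables of $S$. The indecomposables of an augmented $\E_2$-algebra are its reduced twofold bar construction, shifted by $[-2]$ \cite[\S2]{fr}. By the Koszul resolution, the first bar construction of $S$ has the exterior algebra on $U[1]$ as its cohomology. In auxiliary degree $n$, the groups $\mathrm{Tor}_i(\Lambda,\Lambda)$ over this exterior algebra vanish for $i\neq n$, and give $\Gamma^n(U[2])$ for $i=n$. Hence the spectral sequence for the second bar construction degenerates, with the stated result.
\end{proof}

\begin{lem}\label{lem:augmentations}
The space $\Map_{\E_2}(I_L,\Lambda)$ is connected and simply connected.
\end{lem}

\begin{proof}
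Apply Lemma \ref{lem:cells} to $I_L$ and the trivial group. Each $Q_n$ has free cohomology, in degrees $\geq2$. Our space is thus the limit of a tower which starts with a point and has nonempty simply connected fibers $\Map(Q_n,\Lambda)$. All its terms are simply connected, and the transition maps are surjective on $\pi_2$. We conclude by the Milnor sequence.
\end{proof}

\subsection{Construction of the functors $F_L$}\label{ss:F}

\begin{prop}\label{prop:formality}
There is an equivalence $\phi_G:S_G\to A_G$ of $\E_2$-algebras in $\cD(G)$ which induces the isomorphism of Proposition {\rm\ref{prop:cohomology}}.
\end{prop}

\begin{proof}
By Lemma \ref{lem:invariants}(1), for each $n$ we have
\[
\Hom_{\cD(G)}(\Gamma^n(\fh_G),A_G[i])=\bigl(\Sym^n(\fh_G^*)\otimes H^i(A_G)\bigr)^G.
\]
Taking $n=1$ and $i=2$, we lift the isomorphism $\fh_G\cong H^2(A_G)$ to a morphism $S_G^{(1)}\to A_G$. By Lemma \ref{lem:cells}, the obstruction to extending from $S_G^{(n-1)}$ to $S_G^{(n)}$ lies in the above group for $i=3$, which is zero. We obtain a morphism $S_G\to A_G$. It has the required effect on $H^2$, and so on all of the cohomology.
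\end{proof}

Fix $\phi_G$. Let $s^M_L:S_L\to S_M$ be the inclusion, and \emph{define}
\begin{equation}\label{eqn:phi}
\phi_L:=f^G_L\circ\phi_G\circ s^G_L:\ S_L\to A_L.
\end{equation}
By Proposition \ref{prop:cohomology}, this is an equivalence of $\E_2$-algebras in $\cD(L)$. On invariants it identifies $I_L$ with $R_L$. Using Lemma \ref{lem:augmentations}, choose once and for all a path from $\epsilon_L$ to the standard augmentation of $I_L$. Lemmas \ref{lem:invariants} and \ref{lem:EM} then give an equivalence of associative algebras in $\cD(L)$:
\begin{equation}\label{eqn:psi}
\psi_L:\ \Lambda[\cN_L]\simeq\Lambda\otimes_{I_L}S_L\simeq\Lambda\otimes_{R_L}A_L\simeq N_L.
\end{equation}

Now let $k$ be as in Theorem \ref{thm:main}, so that $k$ is a $\Lambda$-algebra. We extend scalars in \eqref{eqn:psi} and take compact objects in \eqref{eqn:modules}. This gives an equivalence $\scC_L^{\{1\}}\simeq\DGC^L(\cN_L)$. We define $F_L$ by precomposing it with $\Theta_L^{-1}$. Property (1) of Theorem \ref{thm:main} follows from the $\scR_L$-linearity of \eqref{eqn:modules} and the last assertion of Proposition \ref{prop:fusion}. The equivariant version is defined in the same way, using $\phi_L$.

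\section{Hyperbolic localization and restriction}\label{sect:levi}

\subsection{The algebra $\beta(A)$}\label{ss:beta}

In this subsection $k$ is arbitrary. Fix a central cocharacter $\eta$ of $L$. It decomposes $\cV=\cD(L)$ as $\prod_{n\in\Z}\cV_n$. We write $X_n$ for the component of $X$ of \emph{weight} $n$. If $A$ is an $\E_2$-algebra in $\cV$, then $A_0\to A$ is an $\E_2$-morphism.

Let $B$ be an $\E_2$-algebra of weight $0$. By a \emph{partial morphism} from $A$ to $B$ we mean a pair $(a,b)$, where $a:A_0\to B$ is an $\E_2$-morphism and $b:A\to B$ is a morphism of $A_0$-algebras. Here $B$ is an $A_0$-algebra via $a$. Partial morphisms form a space, and can be composed with $\E_2$-morphisms out of $B$. An $\E_2$-morphism $f:A\to B$ has an underlying partial morphism $\underline f$.

Let $\scM=\Mod_A(\cV)$, a $\cV$-linear monoidal category. Let $\scM_{\geq n}$ be the subcategory generated under colimits by the modules $A\otimes X$, where $X$ has weights $\geq n$. Then $\scM_{\geq0}$ is a monoidal subcategory, in which $\scM_{\geq1}$ is a two-sided ideal. So the quotient $\overline\scM=\scM_{\geq0}/\scM_{\geq1}$ is a $\cV_0$-linear monoidal category. We define $\beta(A)$ as the endomorphism object in $\cV_0$ of its unit. By \cite[\S4.8.5]{lu} this is an $\E_2$-algebra, and the quotient functor induces an $\E_2$-morphism
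\[
u:A_0\to\beta(A).
\]

The right orthogonal of $\scM_{\geq1}$ in $\scM$ consists of the modules with weights $\leq0$. The localization $\tau X$ of a module $X$ is the colimit of the sequence obtained by iterating
\begin{equation}\label{eqn:tau}
X\ \to\ \cone(A\otimes X_{\geq1}\to X).
\end{equation}
Indeed this morphism is zero in weights $\geq1$, and its fiber is in $\scM_{\geq1}$.

The module $\tau A$ is the image of the unit under the lax monoidal embedding $\overline\scM\to\scM_{\geq0}$, so it is an $A$-algebra. The monoidal functor $\Mod_{A_0}(\cV_0)\to\overline\scM$ factors through extension of scalars along $u$, and its right adjoint is $X\mapsto X_0$. Hence $(\tau A)_0=\beta(A)$ as $A_0$-algebras. On $A_0$-modules with weights $\leq0$, projection to weight $0$ is a monoidal transformation. We obtain a morphism of $A_0$-algebras
\[
\pi:A\to\tau A\to(\tau A)_0=\beta(A).
\]
Thus $(u,\pi)$ is a partial morphism from $A$ to $\beta(A)$.

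\begin{lem}\label{lem:beta}
\begin{enumerate}
\item Let $B$ have weight $0$. Every $\E_2$-morphism $f:A\to B$ induces an $\E_2$-morphism $\beta(f):\beta(A)\to B$ such that $\underline f\simeq\beta(f)\circ(u,\pi)$.
\item Assume that $H^\bullet(A)=\Sym(U[-2])$, where $U\in\Rep(L)$ and each $U_n$ is free over $k$. Then $u$ induces on cohomology the projection $\Sym(U[-2])_0\to\Sym(U_0[-2])$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extension of scalars $f^*$ is monoidal and $\cV$-linear, and it respects the subcategories $\scM_{\geq n}$. It therefore induces a monoidal functor on the quotients, commuting with the quotient functors. On endomorphisms of the units we get $\beta(f):\beta(A)\to\beta(B)$, with $\beta(f)u_A\simeq u_Bf|_{A_0}$. As $B$ has weight $0$, we have $\tau B=B$. So $u_B$ is an equivalence, which we use to identify $\beta(B)$ with $B$.

Passing to the right adjoints of the quotient functors gives a morphism of algebras $f^*(\tau A)\to\tau B=B$, that is, a morphism of $A$-algebras $\tau A\to B$. Its composition with $A\to\tau A$ is the unit $f$ of the $A$-algebra $B$. As a morphism of $A_0$-algebras it factors through the projection $\tau A\to(\tau A)_0$, by naturality of that projection, and its component of weight $0$ is $\beta(f)$. This is the required equivalence of partial morphisms.

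(2) By \eqref{eqn:tau}, $\tau$ commutes with restriction along $\eta$, so we may assume that $L=\Gm$. Let $(b_i)$ be a homogeneous basis of $U_{\geq1}$, and let $X$ be the tensor product over $A$ of the modules $\cone(b_i)$. The fiber of $A\to X$ is in $\scM_{\geq1}$. Moreover $H^\bullet(X)=\Sym((U/U_{\geq1})[-2])$ has weights $\leq0$. Hence $X=\tau A$, and we take the component of weight $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

The description of $H^\bullet(A_L)$ is Proposition \ref{prop:cohomology}. Assertion (1) follows from \eqref{eqn:modules}, precomposed with $\Theta_L^{-1}$, and Lemma \ref{lem:EM}.

From now on $\eta=2\rhov_M-2\rhov_L$, so that $(\fh_M)_0=\fh_L$. By Lemma \ref{lem:beta}(2) and Proposition \ref{prop:cohomology}, the morphisms $u$ and $f^M_L|_{(A_M)_0}$ induce the same surjection on cohomology. Hence $\beta(f^M_L):\beta(A_M)\to A_L$ is an equivalence. By Lemma \ref{lem:beta}(1) it identifies $\pi$ with $f^M_L$. \qed

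\subsection{Proof of Theorem \ref{thm:main}}

Only property (2) remains to be proved. We first work over $\Lambda$. Set
\[
g:=\phi_L^{-1}\circ f^M_L\circ\phi_M:\ S_M\to S_L,
\]
and let $s=s^M_L$. By \eqref{eqn:phi} and transitivity,
\[
g\circ s\ \simeq\ \phi_L^{-1}f^M_Lf^G_M\phi_Gs^G_L\ \simeq\ \id\ =\ \pr\circ s
\]
as $\E_2$-morphisms. The morphism $s$ takes values in $(S_M)_0$, and $us:S_L\to\beta(S_M)$ is an equivalence by Lemma \ref{lem:beta}(2). By Lemma \ref{lem:beta}(1), both $\beta(g)$ and $\beta(\pr)$ are inverse to $us$. They are therefore homotopic, and the same lemma gives an equivalence of partial morphisms
\begin{equation}\label{eqn:partial}
\underline g\ \simeq\ \underline\pr.
\end{equation}
In particular $g\simeq\pr$ as morphisms of associative algebras in $\cD(L)$. After extension of scalars to $k$, this proves the equivariant version of the theorem.

It remains to remove the equivariance. Let $(a,b)$ be any partial morphism from $S_M$ to $S_L$. Since $L$ acts trivially on $I_M$, the restriction of $a$ to $I_M\subset(S_M)_0$ corresponds by adjunction to an $\E_2$-morphism $r:I_M\to S_L^{hL}=I_L$. Then $b$ is a morphism of $I_M$-algebras, where $I_M$ acts on $S_L$ through $r$. Given a path from $\epsilon_Lr$ to $\epsilon_M$, extension of scalars produces a morphism of associative algebras in $\cD(L)$:
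\begin{equation}\label{eqn:reduced}
\Lambda\otimes_{I_M}S_M\to\Lambda\otimes_{I_L}S_L.
\end{equation}
By Lemma \ref{lem:augmentations} such a path exists and is unique up to homotopy. Hence the homotopy class of \eqref{eqn:reduced} depends only on the equivalence class of $(a,b)$.

For $\underline\pr$ we may use the path coming from the strict compatibility of the standard augmentations. Then \eqref{eqn:reduced} is the restriction morphism $\Lambda[\cN_M]\to\Lambda[\cN_L]$. For $\underline g$ we may use the path obtained by taking invariants in \eqref{eqn:square}. By naturality of the morphism in Lemma \ref{lem:EM}, \eqref{eqn:reduced} is then identified by $\psi_M$ and $\psi_L$ with $N_M\to N_L$. So \eqref{eqn:partial} shows that the square
\[
\xymatrix@R=0.6cm{\Lambda[\cN_M]\ar[r]^-{\psi_M}\ar[d]&N_M\ar[d]\\ \Lambda[\cN_L]\ar[r]^-{\psi_L}&N_L}
\]
of associative algebras in $\cD(L)$ commutes up to homotopy. We tensor it with $k$ and pass to categories of modules. The left-hand arrow gives $(i^M_L)^*$, and the right-hand one gives $h^M_L=\Theta_L^{-1}\fR^M_L\Theta_M$. This is the desired isomorphism of functors. \qed

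\section{Bad characteristic}\label{sect:bad}

In this section we prove Proposition \ref{prop:bad}. Let $p$ be the characteristic of $k$, and write $C=k[Z]$, $N=N_G$, $A=A_G$. Suppose that $F$ exists.

\subsection{Generation in degree $2$}

The equivalence $F$ gives isomorphisms of hypercohomology groups $H^n(G,V\otimes N)\cong H^n(G,V\otimes C)$, natural in $V$. They extend to all rational modules $V$ by passing to colimits. Taking $V=k[G]$, and using naturality for the comultiplication, we get an isomorphism of graded $G$-modules $H^\bullet(N)\cong C$.

We claim that the algebra $H^\bullet(N)$ is generated in degree $2$. An element of $C^{2n}=(k[G]\otimes C^{2n})^G$ lifts to $(C^2)^{\otimes n}=(k[G]\otimes(C^2)^{\otimes n})^G$. It is therefore represented, for some $V\subset k[G]$, by a composition
\[
C\to(C^2)^*\otimes C[2]\to\cdots\to((C^2)^*)^{\otimes n}\otimes C[2n]\to V\otimes C[2n]
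\]
of morphisms of degrees $2$ and $0$ between free modules. Applying $F^{-1}$, we see that each class in $H^{2n}(N)$ is a matrix coefficient of such a composition of morphisms between free $N$-modules. The claim follows.

\subsection{Torsion primes}

The Leray spectral sequences for the costalks of the $\cS_G(V)$ give an $H^\bullet(B\Hv)$-linear spectral sequence
\[
H^\bullet(B\Hv)\otimes H^\bullet(N)\ \Rightarrow\ H^\bullet(A).
\]
The space $B\Hv$ is simply connected, with $\pi_2$ free and $\pi_3=0$; so $H^3(B\Hv)=0$. Together with \eqref{eqn:connected} and Proposition \ref{prop:cohomology}, this gives
\begin{equation}\label{eqn:H2}
H^2(N)\cong\fh_G/H^2(B\Hv),
\end{equation}
where $G$ acts trivially on $H^2(B\Hv)$. By the claim above, $H^\bullet(A)\to H^\bullet(N)$ is surjective. The spectral sequence therefore degenerates, and $H^\bullet(B\Hv)$ embeds in $H^\bullet(A)$. So it is concentrated in even degrees, and $p$ is not a torsion prime for $\Hv$.

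\subsection{The remaining primes}

By the list of torsion primes \cite{bo}, $\Hv$ must have a factor of type $C_n$ with $n\geq2$ and $p=2$, or of type $G_2$ with $p=3$. Consider the roots of the corresponding factor of $G$.

In both cases the span $\mathfrak s\subset\fg'$ of the elements $X_\alpha$ and $[X_\alpha,X_{-\alpha}]$, for $\alpha$ short, is a $G$-submodule. It is the image of the kernel of the differential of the special isogeny of the simply connected group. Its annihilator in $(\fg')^*$ contains the weight spaces of the long roots, and has no short root as a weight. Since $C^2$ is a quotient of $(\fg')^*$, the submodule of $C^2$ generated by the weight spaces of the long roots has no short root as a weight.

On the other hand, let $\alpha$ and $\alpha'$ be adjacent simple roots, with $\alpha$ short and $\alpha'$ long. Then $\alpha+\alpha'$ is short, and $[X_\alpha,X_{\alpha'}]=\pm X_{\alpha+\alpha'}$ has nonzero image in \eqref{eqn:H2}. This contradicts the isomorphism $H^2(N)\cong C^2$. \qed

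\end{document}
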